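\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sat}{\mathcal{S}}
\newcommand{\ic}{\mathrm{IC}}
\newcommand{\kd}{\mathcal{D}}
\newcommand{\kl}{\mathcal{L}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\inv}{inv}

\title{Invariant tensors, convolution fibres and structure constants
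of the spherical Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every root datum we decide, in terms of representations of the dual group,
which structure constants of the spherical Hecke algebra are nonzero. We also
determine their degrees and leading coefficients, including the cases where the
tensor product multiplicity vanishes. For this we compute the weight graded
equivariant homology of convolution fibres in the affine Grassmannian. It is the
twisted Hodge cohomology of a moduli stack of triples of flags for the dual group.
\end{abstract}

\section{Introduction}

Fix a reduced root datum $\Phi=(X,\phi,X^\vee,\phi^\vee)$ and positive roots
$\phi^+$. Write $W$ for the Weyl group, $r$ for the rank of $X$, $\rho$ for half
the sum of $\phi^+$ and $X^\vee_+$ for the dominant coweights. Let $G$ be the
split group over $\IF_q$ defined by $\Phi$. Let $G^\vee$ be its complex dual group,
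with Lie algebra $\g$ and standard Borel subalgebra $\mathfrak b$. For
$\lambda\in X^\vee_+$ the simple $G^\vee$-module $V(\lambda)$ has a highest weight
vector $v_\lambda$, character $s_\lambda$ and dual $V(\lambda^*)$. Put
$W_\lambda(t)=\sum_{w\lambda=\lambda}t^{l(w)}$. The Hall--Littlewood polynomials
and their structure constants are given by
\[
P_\lambda=\frac1{W_\lambda(t)}\sum_{w\in W}
 w\Big(x^\lambda\prod_{\alpha\in\phi^+}
 \frac{1-tx^{-\alpha^\vee}}{1-x^{-\alpha^\vee}}\Big),
\qquad
P_\lambda P_\mu=\sum_{\nu\in X^\vee_+}f_{\lambda\mu}^\nu(t)\,P_\nu .
\]
The numbers $q^{\langle\rho,\lambda+\mu-\nu\rangle}f_{\lambda\mu}^\nu(q^{-1})$ are
the structure constants of the spherical Hecke algebra of $G$. They count the
$\IF_q$-points of the convolution fibres $F_{\lambda\mu}^\nu$, that is, triangles
with side lengths $\lambda,\mu,\nu$ over a fixed base in the affine building.
Schwer~\cite{Sch} expressed them as sums over positively folded galleries.

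Kapovich, Leeb and Millson~\cite{KLM} studied how the nonvanishing of these
constants is related to the representations of $G^\vee$. The value
$f_{\lambda\mu}^\nu(0)$ is the multiplicity $c_{\lambda\mu}^\nu$ of $V(\nu)$ in
$V(\lambda)\otimes V(\mu)$. So if $c_{\lambda\mu}^\nu\neq0$, the structure
constant is nonzero and its leading term is known (see also~\cite{Ha,Sch}). But
there are triples with $c_{\lambda\mu}^\nu=0$ and $f_{\lambda\mu}^\nu\ne0$
\cite{KLM}, and for these the tensor product does not give the leading term. Our
first theorem supplies the missing invariants.

Let $N_\lambda^d\subset V(\lambda)\otimes\Sym^d\g$ be the $G^\vee$-submodule
generated by $v_\lambda\otimes\Sym^d\mathfrak b$. Put
$(\lambda_1,\lambda_2,\lambda_3)=(\lambda,\mu,\nu^*)$ and let
\[
I^d=I^d(\lambda_1,\lambda_2,\lambda_3)\subset
\big(V(\lambda_1)\otimes V(\lambda_2)\otimes V(\lambda_3)
 \otimes\Sym^d\g\big)^{G^\vee}
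\]
consist of the invariant tensors which lie in
$N^d_{\lambda_i}\otimes\bigotimes_{k\ne i}V(\lambda_k)$ for each $i=1,2,3$.
Thus $\dim I^0=c_{\lambda\mu}^\nu$. In section~\ref{sec:constants} we prove

\begin{theorem}\label{th:criterion}
Let $\lambda,\mu,\nu\in X^\vee_+$. Then $f_{\lambda\mu}^\nu\neq0$ if and only if
$I^d\neq0$ for some $d$. If $\delta$ is the least such $d$, then
\[
f_{\lambda\mu}^\nu(t)\in(\dim I^\delta)\,t^\delta+t^{\delta+1}\IZ[t].
\]
The fibre $F_{\lambda\mu}^\nu$ has dimension
$\langle\rho,\lambda+\mu-\nu\rangle-\delta$, and exactly $\dim I^\delta$ of its
geometric irreducible components have this dimension.
\end{theorem}

The criterion also applies to unequal parameters (remark~\ref{re:parameters}).
The number $\delta$ can be arbitrarily large (example~\ref{ex:lagrangian}).

Theorem~\ref{th:criterion} describes the top homology of the fibre. The remaining
homology also has a meaning for the dual group. Let $Y_\lambda$ be the closed
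$G^\vee$-orbit in the space of lines of $V(\lambda)^*$ and let
$\kl_\lambda=\mathcal O(1)$, so that $H^0(Y_\lambda,\kl_\lambda)=V(\lambda)$. Put
$Y=\prod_iY_{\lambda_i}$ and $\kl=\boxtimes_i\kl_{\lambda_i}$. The $p$-forms on
the stack $[Y/G^\vee]$ are represented by the Cartan complex
\[
\mathbf\Omega^p=\big(\Omega_Y^p\to\Omega_Y^{p-1}\otimes\g^*\to\dots\to
\mathcal O_Y\otimes\Sym^p\g^*\big).
\]
It sits in degrees $0,\dots,p$, and its differential is contraction with the
vector fields of the action. Let $Y^{ss}$ be the semistable locus of $\kl$.

On the other side let $G_\nu\subset G$ be the centralizer of $\nu$; it acts on
$F_{\lambda\mu}^\nu$. We write $H_m$ for $\ell$-adic Borel--Moore homology over
$\overline{\IF}_q$, $H_m^{G_\nu}$ for its equivariant version and $\gr_w$ for the
part of Frobenius weight $w$. We identify $\Ql$ with $\IC$.

\begin{theorem}\label{th:fibres}
Put $e=\langle\rho,\lambda+\mu-\nu\rangle$ and
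$B^n=H^{G_\nu}_{2e-n}(F_{\lambda\mu}^\nu)(-e)$. Only even weights occur in $B^n$,
and for all $p,j$
\[
\gr_{2p}B^{p+j}\;\cong\;H^j(Y,\mathbf\Omega^p\otimes\kl)^{G^\vee}
\;\cong\;H^j(Y^{ss},\mathbf\Omega^p\otimes\kl)^{G^\vee}.
\]
For $j=p$ these spaces have dimension $\dim I^p$.
\end{theorem}

There is a parallel result for the Satake coefficients, the coefficients of the
monomials in $P_\lambda$. They count points on the intersections
$T_\mu\cap\Gr^\lambda$ of semi-infinite and spherical orbits. In
section~\ref{sec:satake} we prove

\begin{theorem}\label{th:satake}
Let $\lambda\in X^\vee_+$, $\mu\in X^\vee$ and $e=\langle\rho,\lambda-\mu\rangle$.
Only even weights occur in $H_\bullet(T_\mu\cap\Gr^\lambda)(-e)$, and
\[
\gr_{2p}\big(H_{2e-p-j}(T_\mu\cap\Gr^\lambda)(-e)\big)\cong
H^j(Y_\lambda,\Omega^p\otimes\kl_\lambda)_\mu ,
\]
where the right hand side is the $\mu$-weight space.
\end{theorem}

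Theorem~\ref{th:fibres} becomes explicit in two situations, treated in
section~\ref{sec:git}.

\begin{corollary}\label{co:rigid}
Assume that $Y^{ss}$ is a single orbit $G^\vee y$. Let $A$ be the stabilizer of $y$
and $\mathfrak a$ its Lie algebra. Then $B^n=0$ for odd $n$, we have
$B^{2p}\cong(\Sym^p\mathfrak a^*\otimes\kl_y)^A$, and
\[
f_{\lambda\mu}^\nu(t)=(1-t)^rW_\nu(t)\sum_{p\ge0}
 \dim(\Sym^p\mathfrak a^*\otimes\kl_y)^A\;t^p .
\]
\end{corollary}

\begin{corollary}\label{co:stable}
Assume that all points of $Y^{ss}$ have finite stabilizers. For all large $N$ the
following holds for the triple $(N\lambda,N\mu,N\nu)$. The group $B^n$ is pure of
weight $2n$, we have
\[
f_{N\lambda,N\mu}^{N\nu}(t)=(1-t)^rW_\nu(t)\sum_n(\dim B^n)(-t)^n,
\]
and this polynomial is nonzero if and only if $c_{N\lambda,N\mu}^{N\nu}\ne0$.
\end{corollary}

These results do not settle the saturation conjecture of Kapovich and
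Millson~\cite{KM} for simply laced groups, which was proved in type $A$
in~\cite{KT} and in type $D$ in~\cite{OA}. Our criterion is exact in all types,
but it is not a system of linear inequalities.

The proofs rest on the description of extensions between spherical perverse sheaves
by Ginzburg~\cite{Gi} and by Bezrukavnikov and Finkelberg~\cite{BF}, recalled in
section~\ref{sec:grass}. In section~\ref{sec:modules} we attach to $P_\lambda$ a
module $M_\lambda$ over the polynomial functions on $\g$. Modules of this kind were
studied by Broer~\cite{Br}, and Ginzburg and Riche~\cite{GR} related their version
for the full flag variety to costalks on the affine Grassmannian. In
section~\ref{sec:resolutions} we prove the parabolic form of this relation and lift
free resolutions of $M_\lambda$ to sheaves. The lifting is an instance of the method
of weight complexes~\cite{Bo}. Galashin and Lam~\cite{GL} computed the cohomology
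of open Richardson varieties from Soergel bimodules in a similar spirit. Pavings of
convolution fibres by products of affine spaces and tori are known
(\cite{CHS,Ha2}), but such a paving does not determine the individual homology
groups.

\section{Affine Grassmannian}\label{sec:grass}

This section collects the known results that we use.

Let $\Gr$ be the affine Grassmannian of $G$, with base point $o$ and uniformizer
$\varpi$, and let $K$ be the positive loop group. The orbit
$\Gr^\lambda=K\varpi^\lambda o$ is smooth of dimension
$d_\lambda=2\langle\rho,\lambda\rangle$. The stabilizer of $\varpi^\lambda o$ in
$K$ is the semidirect product of $G_\lambda$ and a connected prounipotent group.
Denote the relative position of two points by $\inv(x,y)\in X^\vee_+$. Then
\[
F_{\lambda\mu}^\nu=\{x\in\Gr^\lambda\mid\inv(x,\varpi^\nu o)=\mu\}.
\]
Macdonald's formula for the Satake transform (see~\cite{NR,Sch}) gives
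\begin{equation}\label{eq:count}
|F_{\lambda\mu}^\nu(\IF_{q^a})|
 =q^{a\langle\rho,\lambda+\mu-\nu\rangle}f_{\lambda\mu}^\nu(q^{-a})
 \qquad(a\geq1).
\end{equation}

Let $\kd$ be the $K$-equivariant bounded derived category of mixed $\Ql$-sheaves on
$\Gr$ with finite dimensional support. Fix $q^{1/2}$ and write
$A\langle n\rangle=A[n](n/2)$. By $\Hom^n(A,A')$ we always mean equivariant
morphisms $A\to A'[n]$ \emph{over $\overline{\IF}_q$}. Frobenius acts on this
space. We need two facts from~\cite[5.1]{BBD}. They carry over to the equivariant
setting through smooth approximations of the Borel construction.
\begin{enumerate}
\item[(W1)] Every Frobenius invariant element of $\Hom^0(A,A')$ comes from a
morphism in $\kd$.
\item[(W2)] If $A$ has weights $\le0$ and $A'$ has weights $\ge w$, then
$\Hom^n(A,A')$ has weights $\ge n+w$.
\end{enumerate}

Let $\ic_\lambda$ be the intersection complex of $\overline{\Gr^\lambda}$,
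normalized to be perverse and pure of weight $0$. Over $\overline{\IF}_q$ these
objects generate the equivariant derived category, because the stabilizers are
connected. The Satake functor $\Sat$ sends $V(\lambda)$ to $\ic_\lambda$ and tensor
products to convolutions (\cite{MV,Zhu}). Put $S=\bigoplus_dS^d$ with
$S^d=\Sym^d\g^*$. We use an invariant nondegenerate form to pass between $\g$ and
$\g^*$.

\begin{theorem}[{\cite[theorems 4 and 5, section 6]{BF}}]\label{th:bf}
For finite dimensional $G^\vee$-modules $V,V'$ the group
$\Hom^n(\Sat V,\Sat V')$ vanishes for odd $n$. There are isomorphisms
\[
\Hom^{2d}(\Sat V,\Sat V')\cong\Hom_{G^\vee}(V,V'\otimes S^d)
\]
which turn composition and convolution into composition and tensor product over $S$
of maps between the free modules $V\otimes S$. Frobenius acts on
$\Hom^{2d}(\Sat V,\Sat V')$ by the scalar $q^d$.
\end{theorem}

The last assertion holds because equivariant cohomology is faithful on these
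morphisms and Frobenius acts on $H^i_K(\Gr,\ic_\lambda)$ by $q^{i/2}$. The case
$V=V'=\IC$ identifies $H^\bullet_K(\mathrm{pt})$ with $S^{G^\vee}$. Convolution
from the left with an endomorphism of $\ic_0$ is multiplication by the corresponding
equivariant class. So the isomorphisms above are linear over this ring.

Define the Kostka--Foulkes polynomials by
$s_\kappa=\sum_\lambda K_{\kappa\lambda}(t)P_\lambda$. The complex $\ic_\kappa$ is
pointwise pure and its stalks live in degrees of one parity~\cite{KL}. By
\cite{Lu,Ka},
\begin{equation}\label{eq:stalks}
K_{\kappa\lambda}(t)=\sum_i\dim
 \mathcal H^{-d_\lambda-2i}(\ic_\kappa)_{\varpi^\lambda o}\;t^i .
\end{equation}

Finally let $T_\mu$ be the orbit of $\varpi^\mu o$ under the loop group of the
negative unipotent subgroup of $G$. By~\cite[section 3]{MV} (see~\cite{Zhu} for
$\ell$-adic sheaves), the nonequivariant cohomology with supports satisfies
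\begin{equation}\label{eq:weightfunctor}
H^k_{T_\mu}(\Gr,\Sat V)=
\begin{cases}V_\mu&\text{if }k=2\langle\rho,\mu\rangle,\\
0&\text{otherwise,}\end{cases}
\end{equation}
naturally in $V$. It is a direct summand of $H^k(\Gr,\Sat V)$ and hence pure of
weight $k$.

\section{Hall--Littlewood modules}\label{sec:modules}

A \emph{module} will be a finitely generated graded $G^\vee$-equivariant
$S$-module. Its character $\ch$ records the degree by powers of $t$. We call a
module \emph{free} if it is a sum of shifts of modules $V\otimes S$. Since $G^\vee$
is reductive, every module has a minimal resolution by free modules. It is finite by
the syzygy theorem.

We have $\ch S=(1-t)^{-r}\prod_{\alpha\in\phi}(1-tx^{\alpha^\vee})^{-1}$. Let
$(\cdot,\cdot)$ be the bilinear form for which the $s_\kappa$ are orthonormal. The
orthogonality of the $P_\lambda$ (see~\cite{NR}) reads
\begin{equation}\label{eq:orth}
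(P_\lambda\ch S,P_\mu)=\frac{\delta_{\lambda\mu}}{(1-t)^rW_\lambda(t)} .
\end{equation}

\begin{definition}
For $\lambda\in X^\vee_+$ put
\[
\tilde\g_\lambda=\{(y,\xi)\in Y_\lambda\times\g\mid
 \xi\text{ preserves the line }y\},\qquad
M_\lambda=H^0(\tilde\g_\lambda,\kl_\lambda).
\]
The grading of $M_\lambda$ is by the degree in $\xi$.
\end{definition}

The variety $\tilde\g_\lambda$ is a vector bundle over $Y_\lambda$ whose fibres are
parabolic subalgebras. It is projective over $\g$, so $M_\lambda$ is a module.
Inside $Y_\lambda\times\g$ it is the transversal zero locus of a section of the
pulled back tangent bundle, whose value at $(y,\xi)$ is the vector field of $\xi$
at $y$. So its structure sheaf has the Koszul resolution
\[
\mathcal K_\lambda=\big(\dots\to\Omega^2_{Y_\lambda}\otimes S\to
\Omega^1_{Y_\lambda}\otimes S\to\mathcal O_{Y_\lambda}\otimes S\big),
\]
in which $\Omega^a\otimes S^b$ has homological degree $a$ and internal degree $a+b$.

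\begin{lemma}\label{le:character}
We have $R\Gamma(Y_\lambda,\mathcal K_\lambda\otimes\kl_\lambda)=M_\lambda$ and
$\ch M_\lambda=P_\lambda\ch S$. The graded multiplicity of $V(\kappa)$ in
$M_\lambda$ is
\begin{equation}\label{eq:multiplicity}
\frac{K_{\kappa\lambda}(t)}{(1-t)^rW_\lambda(t)} .
\end{equation}
\end{lemma}

\begin{proof}
If $\mathfrak p$ is a parabolic subalgebra, the determinants of $\g/\mathfrak p$
and of $\mathfrak p$ are inverse characters. So $\tilde\g_\lambda$ has trivial
canonical bundle. As $\kl_\lambda$ is ample relative to the affine variety $\g$,
relative Kodaira vanishing gives $H^i(\tilde\g_\lambda,\kl_\lambda)=0$ for $i>0$.
This is the first claim. It implies
\[
\ch M_\lambda=\ch S\cdot\sum_a(-t)^a\chi(Y_\lambda,\Omega^a\otimes\kl_\lambda).
\]
By localization at the torus fixed points the sum equals
\[
\sum_{w\in W/W_\lambda}w\Big(x^\lambda\prod_{\langle\alpha,\lambda\rangle>0}
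\frac{1-tx^{-\alpha^\vee}}{1-x^{-\alpha^\vee}}\Big),
\]
which is the usual expression of $P_\lambda$ as a sum over cosets. The last claim
follows from~\eqref{eq:orth}.
\end{proof}

In the next lemma a subscript $p$ denotes the part of internal degree $p$.

\begin{lemma}\label{le:koszul}
There are isomorphisms of $G^\vee$-modules
\begin{align*}
\Tor_i^S(M_\lambda,\IC)_p&\cong H^{p-i}(Y_\lambda,\Omega^p\otimes\kl_\lambda),\\
H_i\big(M_{\lambda_1}\otimes^L_SM_{\lambda_2}\otimes^L_SM_{\lambda_3}\big)_p
 &\cong H^{p-i}(Y,\mathbf\Omega^p\otimes\kl).
\end{align*}
\end{lemma}

\begin{proof}
The terms of $\mathcal K_\lambda$ are flat over $S$. The differential of
$\mathcal K_\lambda\otimes_S\IC$ vanishes, and its part of internal degree $p$ is
$\Omega^p[p]$. Together with lemma~\ref{le:character} this proves the first formula.

By the K\"unneth formula over $S$, the derived tensor product in the second formula
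is $R\Gamma(Y,\mathcal K\otimes\kl)$. Here $\mathcal K$ is the external product over
$S$ of the three complexes $\mathcal K_{\lambda_i}$. This is the Koszul complex with
terms $\Omega^a_Y\otimes S$ for the diagonal action on $Y$. Its part of internal
degree $p$ is $\mathbf\Omega^p[p]$.
\end{proof}

\section{Resolutions}\label{sec:resolutions}

We now relate modules to sheaves. For $A\in\kd$ put
\[
\bH(A)=\bigoplus_{d}\bigoplus_{\kappa\in X^\vee_+}
 V(\kappa)\otimes\Hom^{2d}(\ic_\kappa,A).
\]
By theorem~\ref{th:bf}, composition of morphisms makes this a graded equivariant
$S$-module, functorially in $A$, and $\bH(\Sat V)=V\otimes S$. An equivariant
homomorphism $V\otimes S\to\bH(A)$ of degree $d$ is the same as an element of
$\Hom^{2d}(\Sat V,A)$.

\begin{definition}
Call $A\in\kd$ diagonal if $\bH(A)$ is finitely generated and, for every $\kappa$,
the groups $\Hom^n(\ic_\kappa,A)$ vanish for odd $n$ and Frobenius acts on
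$\Hom^{2d}(\ic_\kappa,A)$ by the scalar $q^d$.
\end{definition}

Let $h=(h^n)_{n\in\IZ}$ be a cohomological functor on the equivariant derived
category over $\overline{\IF}_q$. Assume that its values on $\kd$ are finite
dimensional Frobenius modules, compatibly with morphisms, triangles and Tate twists.
We call $h$ \emph{pure} if $h^n(\Sat V)$ is pure of weight $n$ for all $n$ and $V$.
By theorem~\ref{th:bf} a complex of free modules corresponds to a complex
$E_\bullet$ whose terms are sums of objects $\Sat V\langle-2d\rangle$. So we can
apply $h^w$ to it.

\begin{lemma}\label{le:resolution}
Let $A$ be diagonal and $h$ pure. Let $E_\bullet$ correspond to the minimal free
resolution of $\bH(A)$. Then for all $i$ and $w$
\[
\gr_wh^{w-i}(A)\cong H_i\big(h^w(E_\bullet)\big).
\]
\end{lemma}

\begin{proof}
Put $A_0=A$. The surjection $\bH(E_0)\to\bH(A_0)$ is given by a Frobenius invariant
morphism. By (W1) there is a triangle $A_1\to E_0\to A_0\to$ in $\kd$ inducing it.
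The long exact sequences show that $\Hom^\bullet(\ic_\kappa,A_1)$ is the kernel of
$\Hom^\bullet(\ic_\kappa,E_0)\to\Hom^\bullet(\ic_\kappa,A_0)$. Hence $A_1$ is
diagonal and $\bH(A_1)$ is the first syzygy module.

Continuing, we get triangles $A_{k+1}\to E_k\to A_k\to$ such that the composites
$E_{k+1}\to A_{k+1}\to E_k$ are the differentials of $E_\bullet$. For large $k$ we
have $\Hom^\bullet(\ic_\kappa,A_k)=0$ for all $\kappa$. Then $A_k=0$, since the
$\ic_\kappa$ generate.

Fix $w$ and put $h_i=\gr_wh^{w-i}$. Taking a weight component is exact, so there are
long exact sequences
\[
\dots\to h_i(E_k)\to h_i(A_k)\to h_{i-1}(A_{k+1})\to h_{i-1}(E_k)\to\cdots .
\]
By purity $h_i(E_k)=0$ for $i\neq0$ and $h_0(E_k)=h^w(E_k)$. Descending induction on
$k$ gives $h_i(A_k)=0$ for $i<0$. What remains are isomorphisms
$h_i(A_k)\cong h_{i-1}(A_{k+1})$ for $i\ge2$ and exact sequences
\[
0\to h_1(A_k)\to h_0(A_{k+1})\to h^w(E_k)\to h_0(A_k)\to0 .
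\]
Thus $h_0(A_k)$ is the cokernel of $h^w(E_{k+1})\to h^w(E_k)$, and
$h_1(A_k)=H_{k+1}(h^w(E_\bullet))$. The lemma follows, as
$h_i(A_0)\cong h_1(A_{i-1})$ for $i\geq1$.
\end{proof}

Let $j:\Gr^\lambda\to\Gr$ be the inclusion and put
$\nabla_\lambda=j_*\Ql\langle d_\lambda\rangle$. Here $j_*$ is the full derived
direct image, without perverse truncation.

\begin{theorem}\label{th:costandard}
The object $\nabla_\lambda$ is diagonal and $\bH(\nabla_\lambda)\cong M_\lambda$.
The restriction map $V(\lambda)\otimes S\to M_\lambda$ is surjective.
\end{theorem}

\begin{proof}
Put $M=\bH(\nabla_\lambda)$. We proceed in three steps.

\emph{Multiplicities.} By adjunction
$\Hom^\bullet(\ic_\kappa,\nabla_\lambda)
=\Hom^\bullet(j^*\ic_\kappa,\Ql\langle d_\lambda\rangle)$.
The cohomology sheaves of $j^*\ic_\kappa$ are geometrically constant, pure and in
degrees congruent to $d_\lambda$ modulo $2$. The ring
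$H_K^\bullet(\Gr^\lambda)=H^\bullet_{G_\lambda}(\mathrm{pt})$ is even and pure. It
is free of rank $|W\lambda|$ over $H^\bullet_K(\mathrm{pt})=S^{G^\vee}$, and its
Poincar\'e series, with $t$ in degree $2$, is $1/((1-t)^rW_\lambda(t))$.

So the spectral sequence of the truncations of $j^*\ic_\kappa$ degenerates by
parity. Hence $\Hom^n(\ic_\kappa,\nabla_\lambda)$ is pure of weight $n$ and zero for
odd $n$. By~\eqref{eq:stalks} the space $\Hom_{G^\vee}(V(\kappa),M)$ has Poincar\'e
series~\eqref{eq:multiplicity}. It is free over $S^{G^\vee}$ of rank
\begin{equation}\label{eq:rank}
|W\lambda|\,K_{\kappa\lambda}(1)=|W\lambda|\dim V(\kappa)_\lambda .
\end{equation}

\emph{Generators.} Let $\iota$ be the inclusion of the boundary of $\Gr^\lambda$.
The cone of the canonical map $\ic_\lambda\to\nabla_\lambda$ is
$\iota_*\iota^!\ic_\lambda[1]$, which has weights $\ge1$. By (W2) and the purity
just shown,
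\[
\Hom^n(\ic_\kappa,\ic_\lambda)\to\Hom^n(\ic_\kappa,\nabla_\lambda)
\]
is onto. So $M$ is a quotient of $V(\lambda)\otimes S$, and $\nabla_\lambda$ is
diagonal by theorem~\ref{th:bf}.

\emph{Relations.} Let $T^\vee$ be the standard maximal torus and $\mathfrak t$ its
Lie algebra. The set where the coherent sheaf $M$ on $\g$ is not locally free is
closed, invariant and proper. By Chevalley's restriction theorem there is a nonzero
$b\in S^{G^\vee}$ such that $\g_b=\{b\ne0\}$ consists of regular semisimple elements
and $M$ is locally free on $\g_b$.

For $\xi\in\mathfrak t\cap\g_b$ the fibre $M(\xi)$ is a quotient of the
$T^\vee$-module $V(\lambda)$. Its character does not depend on $\xi$, so it is
$W$-invariant. The scheme theoretic fibre of $\g\to\g/\!/G^\vee$ through $\xi$ is
$G^\vee/T^\vee$. So by Frobenius reciprocity the fibre of the $S^{G^\vee}$-module
$\Hom_{G^\vee}(V(\kappa),M)$ at the image of $\xi$ is
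$\Hom_{T^\vee}(V(\kappa),M(\xi))$. The dimension of this space is
therefore~\eqref{eq:rank}. The $s_\kappa$ span the $W$-invariant characters, so
these dimensions determine the character of $M(\xi)$. It must be
$\sum_{\eta\in W\lambda}x^\eta$. Consequently the kernel of $V(\lambda)\to M(\xi)$
is the sum of the weight spaces which are not extremal. This is the common
annihilator of the lines $y\in Y_\lambda$ preserved by $\xi$. By equivariance the
last description holds for all $\xi\in\g_b$.

The first step shows that $M$ has no $b$-torsion. So an element of
$V(\lambda)\otimes S$ maps to zero in $M$ if and only if it does so in $M(\xi)$ for
every $\xi\in\g_b$. This means that its restriction to $\tilde\g_\lambda$ vanishes
over $\g_b$, hence everywhere, since $\tilde\g_\lambda$ is irreducible. Thus $M$ is
the image of $V(\lambda)\otimes S\to M_\lambda$. By the first step and
lemma~\ref{le:character} the modules $M$ and $M_\lambda$ have the same character.
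So they are equal.
\end{proof}

\begin{corollary}\label{co:dual}
The space
$(M_{\lambda_1}\otimes_SM_{\lambda_2}\otimes_SM_{\lambda_3})_d^{G^\vee}$ has
dimension $\dim I^d(\lambda_1,\lambda_2,\lambda_3)$.
\end{corollary}

\begin{proof}
Let $R_\lambda$ be the kernel of $V(\lambda)\otimes S\to M_\lambda$. The annihilator
of its degree $d$ part in $V(\lambda^*)\otimes\Sym^d\g$ is spanned by the tensors
$v\otimes\xi^d$ with $(\IC v,\xi)\in\tilde\g_\lambda$. Every element of a parabolic
subalgebra lies in one of its Borel subalgebras. So each such pair is conjugate to
one with $v\in\IC v_{\lambda^*}$ and $\xi\in\mathfrak b$, and the annihilator is
$N^d_{\lambda^*}$.

By theorem~\ref{th:costandard} the tensor product is the quotient of
$\bigotimes_iV(\lambda_i)\otimes S$ by the sum of the three submodules
$R_{\lambda_i}\otimes\bigotimes_{k\neq i}V(\lambda_k)$. Its invariants of degree $d$
are therefore dual to $I^d(\lambda_1^*,\lambda_2^*,\lambda_3^*)$. Twisting by a
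Chevalley involution of $G^\vee$ identifies this space with
$I^d(\lambda_1,\lambda_2,\lambda_3)$.
\end{proof}

\section{Satake coefficients}\label{sec:satake}

As a first application of lemma~\ref{le:resolution} we prove
theorem~\ref{th:satake}. Consider
\[
h^n(A)=H^{n+2\langle\rho,\mu\rangle}_{T_\mu}(\Gr,A)(\langle\rho,\mu\rangle).
\]
By~\eqref{eq:weightfunctor} this functor is pure, and $h(\Sat V)=V_\mu$ is
concentrated in degree $0$. In particular $h$ kills all morphisms
$\Sat V\to\Sat V'[2d]$ with $d>0$. So if $E_\bullet$ corresponds to a complex
$Q_\bullet$ of free modules, then $h^{2p}(E_\bullet)$ is the $\mu$-weight space of
$(Q_\bullet\otimes_S\IC)_p$, and $h^w(E_\bullet)=0$ for odd $w$.

Lemma~\ref{le:resolution}, theorem~\ref{th:costandard} and lemma~\ref{le:koszul}
now show that $h(\nabla_\lambda)$ has only even weights and that
\[
\gr_{2p}h^{2p-i}(\nabla_\lambda)\cong
H^{p-i}(Y_\lambda,\Omega^p\otimes\kl_\lambda)_\mu .
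\]
Since $\Gr^\lambda$ is smooth, $\Ql\langle d_\lambda\rangle$ is its dualizing
complex shifted by $\langle-d_\lambda\rangle$. Base change between $!$-restriction
and $j_*$ gives $h^n(\nabla_\lambda)=H_{2e-n}(T_\mu\cap\Gr^\lambda)(-e)$. Taking
$i=p-j$ proves theorem~\ref{th:satake}.

\begin{remark}
The module $M_\lambda$ is generated in degree $0$. So lemma~\ref{le:koszul} gives
$H^j(Y_\lambda,\Omega^p\otimes\kl_\lambda)=0$ for $j\ge p$ and $j>0$. By
theorem~\ref{th:satake} all weights of $H^m_c(T_\mu\cap\Gr^\lambda)$ are then
strictly smaller than $m$, unless $m$ is the top degree $2e$.
\end{remark}

\section{Structure constants}\label{sec:constants}

In this section we prove theorem~\ref{th:criterion}, and theorem~\ref{th:fibres}
apart from the passage to $Y^{ss}$. We keep the notation
$(\lambda_1,\lambda_2,\lambda_3)=(\lambda,\mu,\nu^*)$.

We apply section~\ref{sec:resolutions} to the group $G^3$. Its polynomial ring is
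$S^{\otimes3}$, and we take the isomorphisms of theorem~\ref{th:bf} to be the
external products of those for $G$. By the K\"unneth formula and
theorem~\ref{th:costandard}, the object
$\nabla=\nabla_{\lambda_1}\boxtimes\nabla_{\lambda_2}\boxtimes\nabla_{\lambda_3}$
is diagonal, with
\[
\bH(\nabla)=M_{\lambda_1}\otimes_\IC M_{\lambda_2}\otimes_\IC M_{\lambda_3}.
\]
The convolution diagram defines a triangulated functor $C$ from $K^3$-equivariant
complexes on $\Gr^3$ to $K$-equivariant complexes on $\Gr$. It satisfies
$C(A_1\boxtimes A_2\boxtimes A_3)=A_1*A_2*A_3$. Put
\[
h^n(A)=\Hom^n(\ic_0,C(A)).
\]

\begin{lemma}\label{le:tor}
The groups $h^n(\nabla)$ have only even weights, and
\[
\gr_{2p}h^{2p-i}(\nabla)\cong
H_i\big(M_{\lambda_1}\otimes^L_SM_{\lambda_2}\otimes^L_S
 M_{\lambda_3}\big)_p^{G^\vee}.
\]
\end{lemma}

\begin{proof}
A convolution of sheaves $\Sat V$ is perverse and pure of weight $0$. So $h$ is pure
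by theorem~\ref{th:bf}. Let $E_\bullet$ correspond to the minimal free resolution
$Q_\bullet$ of $\bH(\nabla)$ over $S^{\otimes 3}$. The compatibility with
convolution in theorem~\ref{th:bf} gives
\[
h^{2p}(E_\bullet)=(Q_\bullet\otimes_{S^{\otimes3}}S)_p^{G^\vee},
\]
and $h^w(E_\bullet)=0$ for odd $w$. The complex $Q_\bullet\otimes_{S^{\otimes3}}S$
computes the derived tensor product of the three modules over $S$. Taking invariants
is exact, so the claim follows from lemma~\ref{le:resolution}.
\end{proof}

\begin{lemma}\label{le:homology}
We have $h^n(\nabla)\cong B^n$ as Frobenius modules.
\end{lemma}

\begin{proof}
Let $\tilde Z$ be the variety of triples $(x_1,x_2,x_3)$ in $\Gr$ with
$\inv(x_{i-1},x_i)=\lambda_i$, where $x_0=o$. It is smooth of dimension
$D=d_\lambda+d_\mu+d_\nu$, and $C(\nabla)=m_*\Ql\langle D\rangle$ for the map
$m(x_1,x_2,x_3)=x_3$. Put $Z=m^{-1}(o)$.

The functor $\Hom^\bullet(\ic_0,-)$ is the equivariant cohomology of the
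$!$-restriction to $o$. This restriction commutes with $m_*$, for which $m$ need not
be proper. Hence
\[
h^n(\nabla)=H^K_{D-n}(Z)(-D/2).
\]
On $Z$ the point $x_2$ runs through $\Gr^\nu$, and the fibre over $\varpi^\nu o$ is
$F_{\lambda\mu}^\nu$. The prounipotent part of the stabilizer does not affect
equivariant homology. So
$H^K_k(Z)=H^{G_\nu}_{k-2d_\nu}(F_{\lambda\mu}^\nu)(d_\nu)$. Finally $D-2d_\nu=2e$.
\end{proof}

Combine these lemmas with lemma~\ref{le:koszul} for $i=p-j$. This gives the evenness
of the weights and the first isomorphism of theorem~\ref{th:fibres}. The case $i=0$
and corollary~\ref{co:dual} give its last assertion,
\begin{equation}\label{eq:pure}
\dim\gr_{2d}B^{2d}=\dim I^d .
\end{equation}

\begin{proof}[Proof of theorem~\ref{th:criterion}]
Write $F=F_{\lambda\mu}^\nu$. If $F$ is empty, then $f_{\lambda\mu}^\nu=0$
by~\eqref{eq:count} and all $I^d$ vanish by~\eqref{eq:pure}.

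Otherwise put $\delta=e-\dim F$, and let $c>0$ be the number of geometric components
of maximal dimension. Equivariant Borel--Moore homology vanishes above degree
$2\dim F$. Since $G_\nu$ is connected, in degree $2\dim F$ it has the fundamental
classes of these $c$ components as a basis. So $B^n=0$ for $n<2\delta$, and
$B^{2\delta}$ is pure of weight $2\delta$ and has dimension $c$. By~\eqref{eq:pure}
we get $I^d=0$ for $d<\delta$ and $\dim I^\delta=c$.

Let $a$ tend to infinity through the integers for which all components are defined
over $\IF_{q^a}$. The Lang--Weil estimate gives
$|F(\IF_{q^a})|\sim c\,q^{a(e-\delta)}$. By~\eqref{eq:count} the lowest term of
$f_{\lambda\mu}^\nu$ is $c\,t^\delta$.
\end{proof}

We also record the Euler characteristic. By lemma~\ref{le:character} the derived
tensor product in lemma~\ref{le:tor} has character $P_\lambda P_\mu P_{\nu^*}\ch S$.
Its invariant part is $(P_\lambda P_\mu\ch S,P_\nu)$. So~\eqref{eq:orth} yields
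\begin{equation}\label{eq:euler}
f_{\lambda\mu}^\nu(t)=(1-t)^rW_\nu(t)
 \sum_{p,n}(-1)^n\,(\dim\gr_{2p}B^n)\,t^p .
\end{equation}
Theorem~\ref{th:criterion} does not follow from this identity alone. One has to
know that the lowest term does not cancel, and this is what the homology of $F$
provides.

\begin{remark}\label{re:parameters}
Consider the spherical Hecke algebra of $\Phi$ with parameters $q_s>1$ which need
not be equal. By~\cite[section 4]{Sch}, a structure constant is a positive multiple
of a sum of products of the numbers $q_s$ and $q_s-1$. The sum runs over a set of
galleries which does not depend on the parameters. So the nonvanishing criterion of
theorem~\ref{th:criterion} holds for all such parameters.
\end{remark}

\section{Semistable triples of flags}\label{sec:git}

It remains to replace $Y$ by $Y^{ss}$ and to derive the corollaries. We use the
quantization theorem of Teleman~\cite{Te}, in the form for complexes given
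in~\cite[theorem 3.29]{HL}.

The unstable locus of $Y$ is the union of its Kempf--Ness strata. Each stratum comes
with a cocharacter $\beta$ of $G^\vee$ and a set $Z_\beta$ of $\beta$-fixed points.
Choose signs so that $\beta$ has negative weight on $\kl_y$ for $y\in Z_\beta$. Then
the map $\g_{<0}\to(T_yY)_{<0}$ between the parts of negative weight is injective,
and its cokernel $\mathcal N_y$ is the normal space of the stratum. Let $\eta_y\ge0$
be the weight of $\det\mathcal N_y^*$.

The theorem concerns a bounded complex $\mathcal E$ of equivariant vector bundles.
Suppose that for every stratum and every $y\in Z_\beta$, all $\beta$-weights in the
cohomology of the fibre $\mathcal E_y$ are smaller than $\eta_y$. Then restriction
gives $H^j(Y,\mathcal E)^{G^\vee}\cong H^j(Y^{ss},\mathcal E)^{G^\vee}$ for all $j$.

\begin{lemma}[{compare~\cite[section 7]{Te}}]
The complex $\mathbf\Omega^p\otimes\kl$ satisfies this hypothesis.
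\end{lemma}

\begin{proof}
The fibre $\mathbf\Omega^p_y$ is the $p$-th graded exterior power of the complex
$T_y^*Y\to\g^*$. Split this complex according to the weights of $\beta$. Its part of
positive weight is quasi-isomorphic to $\mathcal N_y^*$, placed in degree $0$. All
weights in the exterior algebra of $\mathcal N_y^*$ are at most $\eta_y$. The
remaining part contributes only weights $\le0$. So the weights in the cohomology of
$\mathbf\Omega^p_y$ are at most $\eta_y$. Tensoring with $\kl_y$ makes the
inequality strict.
\end{proof}

This completes the proof of theorem~\ref{th:fibres}.

\begin{proof}[Proof of corollary~\ref{co:rigid}]
The quotient map of $Y^{ss}$ is affine and its target is a point. So
$Y^{ss}=G^\vee/A$ is affine and $A$ is reductive. The map $T_y^*Y\to\g^*$ is
injective with cokernel $\mathfrak a^*$. Hence on $Y^{ss}$ the complex
$\mathbf\Omega^p$ is quasi-isomorphic to the homogeneous bundle with fibre
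$\Sym^p\mathfrak a^*$, placed in degree $p$. So
$H^j(Y^{ss},\mathbf\Omega^p\otimes\kl)^{G^\vee}$ equals
$(\Sym^p\mathfrak a^*\otimes\kl_y)^A$ for $j=p$ and vanishes otherwise. Now apply
theorem~\ref{th:fibres} and~\eqref{eq:euler}.
\end{proof}

\begin{proof}[Proof of corollary~\ref{co:stable}]
Multiplying the weights by $N$ replaces $\kl$ by $\kl^N$ and leaves $Y$ and $Y^{ss}$
unchanged. On $Y^{ss}$ the map $\Omega^1_Y\to\mathcal O_Y\otimes\g^*$ is surjective.
So $\mathbf\Omega^p$ is quasi-isomorphic there to the $p$-th exterior power of its
kernel. This is a vector bundle in degree $0$, and it is zero for large $p$.

The map from $Y^{ss}$ to the projective quotient is affine, and some power $\kl^a$
descends to an ample line bundle. Apply Serre vanishing on the quotient, for each
$p$ and each class of $N$ modulo $a$. For large $N$ we get
\[
H^j(Y^{ss},\mathbf\Omega^p\otimes\kl^N)^{G^\vee}=0
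\quad\text{for all $p$ and all $j>0$.}
\]
By theorem~\ref{th:fibres} the group $B^n$ is then pure of weight $2n$, and $I^d=0$
for $d>0$. The remaining claims follow from~\eqref{eq:euler} and
theorem~\ref{th:criterion}.
\end{proof}

\begin{example}\label{ex:lagrangian}
Let $G^\vee=\mathrm{Sp}(2n)$ with $n=2m$, and let $\lambda=\mu=\nu=k\omega_n$ with
$k$ odd. Then $Y$ is the variety of triples of Lagrangian subspaces. The pairwise
transversal triples form a dense orbit with stabilizer $\mathrm O(n)$. This orbit is
the nonvanishing locus of an invariant section, the product of the three pairwise
determinants. Because there is a dense orbit, the invariant sections of each degree
span at most a line. So the orbit is all of $Y^{ss}$.

The stabilizer acts on $\kl_y$ by the determinant. The polynomials on
$\mathfrak{so}(n)$ which transform by the determinant form a free module of rank one
over the invariants. It is generated by the Pfaffian, of degree $m$, and the basic
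invariants have degrees $2,4,\dots,2m$. Since
$(1-t)^rW_\nu(t)=\prod_{i=1}^n(1-t^i)$, corollary~\ref{co:rigid} gives
\[
f_{\lambda\mu}^\nu(t)=t^m\prod_{i=1}^m(1-t^{2i-1}).
\]
Thus $c_{\lambda\mu}^\nu=0$ and $\delta=m$. The convolution fibre is nonempty, but
its dimension is smaller by $m$ than the semismallness bound. For $m=k=1$ the
structure constant is $q-1$; this is the example for $\mathrm{SO}(5)$
in~\cite{KLM}.
\end{example}

\end{document}
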